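\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Radiation fields determine the spacetime]{Radiation fields determine asymptotically Minkowski spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

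\begin{document}

\begin{abstract}
We study the linear wave equation for a non-trapping Lorentzian metric on $\RR^n$, $n\geq4$, that approaches the Minkowski metric at infinity at an arbitrarily slow polynomial rate. We show that once the frame at null infinity is fixed, the operator taking past radiation fields to future radiation fields determines the metric up to isometry. The metric may be large and time-dependent, and it is not assumed to be known on any open set. Its asymptotic expansion is found from the low frequency behavior of the scattering operator, which encodes the linearized Einstein tensor. The remainder beyond all orders is found by comparing the scales $R$ and $R^{1+\kappa}$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how much of a spacetime can be read off from the radiation fields of its linear waves. Baskin, Vasy and Wunsch \cite{BVW1,BVW2} constructed the Friedlander radiation field on spacetimes modeled on the radial compactification of Minkowski space, and found that its expansion at late times is governed by the geometry at infinity. We prove a converse of a global kind. On an asymptotically Minkowski spacetime, the relation between incoming and outgoing radiation determines the \emph{entire} metric.

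To be precise, let $n\geq4$, write $z=(t,x)\in\RR\times\RR^{n-1}$ and $r=|x|$, and let $m=dt^2-dx^2$. Let $S^\mu$ be the space of functions or tensors on $\RR^n$ with $|\pa^\alpha\phi|\leq C_\alpha\ang z^{\mu-|\alpha|}$ for all $\alpha$. Put $\Gamma_\pm=\{t=\pm r,\ r\geq1\}$ and $\Gamma=\Gamma_+\cup\Gamma_-$, and let $s=t\mp r$ near $\Gamma_\pm$. We call a smooth Lorentzian metric $g$ on $\RR^n$ \emph{asymptotically Minkowski of order $\delta>0$} if
\begin{equation}\label{eq:AM}
g-m\in S^{-\delta},\qquad g^{-1}(ds,ds)=O(r^{-1-\delta})\ \text{ on }\Gamma .
\end{equation}
The second condition says that the cone of the coordinates is asymptotically null, so that $s$ is a correct retarded or advanced time. We call $g$ \emph{non-trapping} if every inextendible null geodesic tends to infinity at both ends. We make no assumption about conjugate points.

A solution of $\Box_gu=0$ has the radiation fields
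\begin{equation}\label{eq:rad}
\cR_\pm[u](s,\omega)=\lim_{r\to\infty}r^{\frac{n-2}2}\,\pa_tu(s\pm r,r\omega).
\end{equation}
The maps $\cR_\pm$ extend to isomorphisms from the finite energy solutions onto $L^2(\RR\times\sphere^{n-2})$ (Proposition~\ref{prop:scat}), and the \emph{scattering operator} is
\[
\cS_g=\cR_+\cR_-^{-1}.
\]
A diffeomorphism $\Psi=\id+\xi$ of $\RR^n$ is said to \emph{fix null infinity} if $\xi\in S^{1-\mu}$ for some $\mu>0$, $\xi$ is bounded on $\Gamma$, and $ds(\xi)\to0$ at infinity along $\Gamma$. Our main theorem says that these diffeomorphisms are the only ambiguity in recovering $g$ from $\cS_g$.

\begin{theorem}\label{thm:main}
Let $g_1,g_2$ be non-trapping asymptotically Minkowski metrics of order $\delta>0$ on $\RR^n$, $n\geq4$. Suppose that
\begin{equation}\label{eq:frame}
(g_1-g_2)(V,V')=O(r^{-1-\delta})
\end{equation}
for Euclidean unit vectors $V,V'$ tangent to $\Gamma$. Then $\cS_{g_1}=\cS_{g_2}$ if and only if $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ that fixes null infinity.
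\end{theorem}

For short range metrics both conditions on $\Gamma$ hold automatically.

\begin{corollary}
A non-trapping metric with $g-m\in S^{-1-\delta}$, $\delta>0$, is determined up to isometry, among all such metrics, by $\cS_g$. In particular, if $\cS_g=\cS_m$ then $g$ is isometric to $m$.
\end{corollary}

\begin{remark}
Long range fields are allowed in Theorem~\ref{thm:main}, and they need not be known in advance. For instance, $g_1$ and $g_2$ may be Schwarzschild metrics of unknown masses near $\Gamma$, written in the Eddington--Finkelstein form $m-2M_jr^{3-n}ds^2$, and may be unrelated perturbations of order $\ang z^{-\delta}$ elsewhere.
\end{remark}

The role of \eqref{eq:frame} is to fix the \emph{supertranslations} $s\mapsto s+f(\omega)$ of null infinity \cite{Sachs}. For the ``normally very short range'' perturbations of \cite{BVW1}, it can be replaced by a normalization of each metric separately. These are the metrics for which $\ang z(g-m)$ is smooth on the radial compactification and $(g-m)(z,z)$ is bounded. Such a metric has a shear $\Sigma_\pm$ at each end of $\Gamma$, which is a trace-free symmetric tensor on $\sphere^{n-2}$. After a change of coordinates one may always assume that $\nabla^A\nabla^B(\Sigma_\pm)_{AB}=0$; see Section~\ref{sec:coords}. We then call the metric \emph{normalized}.

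\begin{theorem}\label{thm:nvsr}
Let $g_1,g_2$ be normalized, non-trapping, normally very short range perturbations of Minkowski space, $n\geq4$. Then $\cS_{g_1}=\cS_{g_2}$ if and only if $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ that fixes null infinity.
\end{theorem}

\begin{remark}
We do not know whether the conclusion survives if the supertranslations are left unfixed. Nor do we treat the more general Lorentzian scattering metrics of \cite{BVW1}, which differ from $m$ to leading order at infinity.
\end{remark}

For static metrics, inverse problems of this type are usually solved by the boundary control method \cite{BK}. S\'a Barreto \cite{SB} combined that method with radiation fields to recover asymptotically hyperbolic metrics, and Joshi and S\'a Barreto \cite{JSB} recovered the expansion at infinity of asymptotically Euclidean metrics. Boundary control rests on Tataru's unique continuation theorem \cite{Tataru}. It extends to coefficients analytic in time \cite{Eskin}, but the unique continuation it needs fails for smooth time-dependent coefficients \cite{Alinhac}. In the smooth category, time-dependent potentials were recovered by Stefanov \cite{Stefanov} on Minkowski space, and by Alexakis, Feizmohammadi and Oksanen \cite{AFO} on known backgrounds satisfying a curvature bound. Time-dependent metrics have been recovered from \emph{nonlinear} equations, starting with Kurylev, Lassas and Uhlmann \cite{KLU}. Hintz, S\'a Barreto, Uhlmann and Zhang \cite{HSUZ} do this using the radiation fields of a semilinear equation. These arguments depend on the interaction of waves.

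The closest earlier work on the linear equation is that of Oksanen, Rakesh and Salo. They showed that a compactly supported perturbation of $m$ with the same boundary measurements as $m$ is flat \cite{ORS1}, and they recently proved semiglobal uniqueness theorems for pairs of metrics \cite{ORS2}. See also \cite{FO} for stability, and \cite{OS} for counterexamples on cylinders. In these works the unknown region is spatially bounded. We take from \cite{ORS1,ORS2} the use of distorted plane waves and of wave coordinates. Our Lemma~\ref{lem:front} is a weighted estimate along a wave front, of the kind developed by Rakesh and Salo \cite{RS} and by Krishnan, Rakesh and Senapati \cite{KRS} from the method of Bukhgeim and Klibanov \cite{BuK}.

The main difficulty here lies at infinity, and has no counterpart in those works. An estimate along a wave front transports knowledge of the metric backward in time. It has to start from a region where the metric is already known, and it needs a front without caustics. We have no known region. Moreover, a wave front entering from past null infinity is flat or converging, so an arbitrarily weak field can focus it before it reaches future null infinity. Sections~\ref{sec:low}, \ref{sec:jets} and \ref{sec:infty} overcome these two obstacles.

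\subsection{A sketch of the proof of Theorem~\ref{thm:main}}

We begin with waves of wavelength $R\gg1$ that enter after advanced time $R$. They never meet the region where the metric is large, so their scattering is given by the Born approximation. Off the diagonal, the Born term integrates the perturbation over spacelike planes of codimension two. From these integrals we recover the linearized Einstein tensor of $g_1-g_2$ by Radon inversion on spacelike hyperplanes. A symbol that solves the linearized vacuum equations is pure gauge. Thus a change of coordinates improves the decay of $g_1-g_2$ by a fixed amount (Section~\ref{sec:low}). Iterating, and keeping track of the action on null infinity, we make $g_1-g_2$ rapidly decreasing (Section~\ref{sec:jets}).

We then pass to wave coordinates and let $H(R)$ measure the difference of the metrics in $|t|\geq R$. A plane wave passing at distance $R$ from the origin has no caustics up to time $R^{1+\kappa}$, if $\kappa$ is small compared with $\delta$. Up to that time we use the estimate of Section~\ref{sec:front}, which loses no derivatives. Beyond it we use the ordinary energy estimate, which is insensitive to caustics but does lose derivatives. Interpolation turns the loss into an exponent slightly below one:
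\[
H(R)\leq R^{C_\eta}H(R^{1+\kappa})^{1-\eta}\qquad\text{for every small }\eta>0 .
\]
When $(1+\kappa)(1-\eta)>1$, a rapidly decreasing function with this property vanishes for large $R$. So the metrics agree for large $|t|$ (Section~\ref{sec:infty}).

Finally, in Section~\ref{sec:interior} we continue the isometry through the remaining slab. Every point is reached from the past by an achronal light ray, and near such a ray the estimate of Section~\ref{sec:front} applies however large the metric is.

\section{Geometric set-up}

\subsection{General hypotheses}

By interpolation of derivatives, a symbol that is pointwise $O(\ang z^{\mu})$ lies in $S^{\mu+\epsilon}$ for all $\epsilon>0$. The same holds for symbols on $\Gamma$. After decreasing $\delta$ we may therefore assume that $\delta<1$, and that the bounds on $\Gamma$ in \eqref{eq:AM} and \eqref{eq:frame} hold in $S^{-1-\delta}(\Gamma)$. We choose the time orientation so that $t$ increases toward the future outside a compact set. We use the standard notation and facts of causality theory \cite{HE,ON}.

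\begin{lemma}
A non-trapping asymptotically Minkowski metric is globally hyperbolic, and $\{t=T\}$ is a Cauchy surface for $|T|$ large.
\end{lemma}

\begin{proof}
Future causal curves cross $\{t=T\}$ only upward, so this surface is achronal, and it has no edge. If its future Cauchy horizon were nonempty, the horizon would contain a past-inextendible null geodesic \cite[Proposition~6.5.3]{HE}, lying in $\{t\geq T\}$. But outside a compact set, causal curves satisfy $|dx/dt|\leq2$. Hence $t\to-\infty$ along a past-directed null geodesic that tends to infinity. The past Cauchy horizon is empty for the same reason.
\end{proof}

\subsection{Estimates for the d'Alembertian}

Write $\Box=\Box_m$ and $L_ku=\pa_\mu(k^{\mu\nu}\pa_\nu u)$. The wave equation of $g$ is $Pu=0$, where
\[
P=|\det g|^{1/2}\Box_g=\Box+L_k,\qquad k=|\det g|^{1/2}g^{-1}-m^{-1}.
\]
Since $n>2$, $k$ determines $g$. By \eqref{eq:AM}, $k$ belongs to the Fr\'echet space
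\[
\cK^\delta=\{k\in S^{-\delta}\text{ symmetric}:\ k(ds,ds)|_\Gamma\in S^{-1-\delta}(\Gamma)\}.
\]
We write $\|k\|$ for a seminorm on this space. Let $Z$ run over the generators of translations, Lorentz transformations and dilations, and set
\[
E_i(u,t)=\sum_{|I|\leq i}\|\pa Z^Iu(t,\cdot)\|_{L^2}.
\]

\begin{lemma}\label{lem:energy}
For $k\in\cK^\delta$,
\begin{equation}\label{eq:Lk}
\sum_{|I|\leq i}\|Z^IL_ku(t,\cdot)\|_{L^2}\leq C\|k\|\ang t^{-1-\delta}E_{i+1}(u,t).
\end{equation}
If $t,t'$ lie in an interval on which $\sup|k|$ is small, then
\begin{equation}\label{eq:energy}
E_i(u,t)\leq CE_i(u,t')+C\sum_{|I|\leq i}\Big|\int_{t'}^t\|Z^IPu\|_{L^2}\,dt''\Big|,
\end{equation}
with $C$ independent of $t,t'$ and uniform on bounded sets of $k$. The estimate \eqref{eq:energy} also holds with the $Z$ restricted to translations.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:ptwise}
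|L_ku|\leq C\|k\|\ang z^{-1-\delta}\sum_{|I|\leq1}|\pa Z^Iu|.
\end{equation}
The first order part of $L_k$ has coefficients in $S^{-1-\delta}$. Outside a conic neighborhood of $\Gamma$ we have $\ang z|\pa\phi|\leq C\sum|Z\phi|$, which handles the second order part. Inside such a neighborhood, let $\bar\pa$ denote the derivatives tangent to the level sets of $s$. Then, as in \cite{LR},
\[
|k^{\mu\nu}\pa_\mu\pa_\nu u|\leq C|k(ds,ds)||\pa^2u|+C|k||\bar\pa\pa u|,\qquad \ang s|\pa\phi|+r|\bar\pa\phi|\leq C\sum|Z\phi| .
\]
The mean value theorem gives $|k(ds,ds)|\leq C\|k\|\ang sr^{-1-\delta}$, and \eqref{eq:ptwise} follows.

We have $[Z,L_k]=L_{\Lie_Zk}$. The space $\cK^\delta$ is preserved by $\Lie_Z$, since translations lower the symbolic order and the other fields are tangent to $\Gamma$. This proves \eqref{eq:Lk}. Also $[Z,\Box]$ is a constant multiple of $\Box=P-L_k$. Hence
\[
|PZ^Iu|\leq C\sum_{|J|\leq|I|}\big(|Z^JPu|+\ang t^{-1-\delta}|\pa Z^Ju|\big).
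\]
For translations the same bound holds with only translations on the right, because $\pa k\in S^{-1-\delta}$. Since $\sup_x|\pa k|$ is integrable in $t$, the standard energy inequality and Gronwall's lemma give \eqref{eq:energy}.
\end{proof}

\subsection{The radiation fields}

A solution has \emph{finite energy} if its Cauchy data lie in $\dot H^1\times L^2$ for large $|t|$. The evolution from $t=-T$ to $t=T$ is an isomorphism of this space. To see this, use Hardy's inequality to split the data into a compactly supported part and a part supported so far out that it only meets the region where $k$ is small. By \eqref{eq:energy}, the energies of a solution at all times with $|t|$ large are then uniformly comparable.

We call a solution \emph{regular} if all $E_i$ are finite for large $|t|$. Smooth solutions with compactly supported Cauchy data, which we call \emph{spatially compact}, are regular and are dense in the energy norm. A \emph{free wave} is a finite energy solution of $\Box u=0$. For free waves the $E_i$ do not depend on $t$.

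\begin{proposition}\label{prop:scat}
For each finite energy solution $u$ of $Pu=0$ there are unique free waves $u_\pm$ with $E_0(u-u_\pm,t)\to0$ as $t\to\pm\infty$. The maps $u\mapsto u_\pm$ are isomorphisms. If $u$ is regular, then $E_i(u-u_\pm,t)\to0$ for all $i$, the function $r^{(n-2)/2}\pa u$ is bounded for large $|t|$, and the limit \eqref{eq:rad} exists locally uniformly and equals $\cR_\pm[u_\pm]$. Consequently $\cR_\pm$ extend to isomorphisms onto $L^2(\RR\times\sphere^{n-2})$.
\end{proposition}

\begin{proof}
If $u$ is regular, Lemma~\ref{lem:energy} shows that $\Box u=-L_ku$ lies in $L^1_tL^2_x$ for large $|t|$, with all its $Z$-derivatives. Solving this error away from $t=\pm\infty$ produces $u_\pm$. Conversely, if $u_\pm$ is a regular free wave then $Pu_\pm=L_ku_\pm$ is integrable in the same sense, and we solve it away to produce $u$. Both constructions are bounded in the energy norm by \eqref{eq:energy}, so they extend by density to mutually inverse maps.

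On free waves, $\cR_\pm$ is an isomorphism onto $L^2$ and the limit \eqref{eq:rad} exists in $L^2_{\mathrm{loc}}$ \cite{Fr,LP}. The Klainerman--Sobolev inequality \cite{Kl} gives
\[
r^{(n-2)/2}|\pa Z^I\phi|\leq CE_{|I|+n}(\phi,t).
\]
Applied to $u_\pm$ it gives boundedness and equicontinuity in $(s,\omega)$, so the convergence is locally uniform. Applied to $u-u_\pm$ it shows that $u$ has the same limit.
\end{proof}

Finite energy solutions $u_1,u_2$ for two metrics $g_1,g_2$ will be called \emph{matched} if $E_0(u_1-u_2,t)\to0$ as $t\to-\infty$. Thus $\cS_{g_1}=\cS_{g_2}$ means that
\begin{equation}\label{eq:matched}
E_0(u_1-u_2,t)\to0\ \text{ as }t\to+\infty\ \text{ for all matched }u_1,u_2 .
\end{equation}
Since the scattering operators are invertible, this condition is invariant under time reversal.

\subsection{Changes of coordinates}\label{sec:coords}

Let $\xi\in S^{1-N}$ be a vector field, with $N\geq\delta$. After cutting $\xi$ off to vanish on a large ball, as we shall do without comment, $\Psi=\id+\xi$ is a diffeomorphism. Taylor's formula gives
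\begin{equation}\label{eq:pull}
\Psi^*g-g-\Lie_\xi m\in S^{-N-\delta}.
\end{equation}

\begin{lemma}\label{lem:inv}
Let $\Psi=\id+\xi$ be a diffeomorphism with $\xi\in S^{1-\mu}$, $\mu>0$. Suppose that $\xi$ is bounded on $\Gamma$ and that $ds(\xi)\to f_\pm(\omega)$ uniformly along $\Gamma_\pm$. If $g$ and $\Psi^*g$ are both non-trapping and asymptotically Minkowski, then for spatially compact solutions
\[
\cR_\pm[u\circ\Psi](s,\omega)=\cR_\pm[u](s+f_\pm(\omega),\omega).
\]
In particular $\cS_{\Psi^*g}=\cS_g$ if $\Psi$ fixes null infinity.
\end{lemma}

\begin{proof}
As $\pa\xi\to0$, the point $\Psi(s\pm r,r\omega)$ has radius $r+O(1)$, direction $\omega+o(1)$, and $s$-coordinate $s+f_\pm(\omega)+o(1)$. Now apply the chain rule and Proposition~\ref{prop:scat}. The last statement follows by density.
\end{proof}

This proves the ``if'' parts of Theorems~\ref{thm:main} and \ref{thm:nvsr}. The same computation shows that a composition of diffeomorphisms fixing null infinity again fixes null infinity.

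We shall need the restriction of $\Lie_\xi m$ to $\Gamma_\pm$. Parametrize the cone by $z=re_0$ with $e_0=(\pm1,\omega)$, and let $e_A=\pa_Ae_0$. Here capital indices, $\nabla$ and $\gamma$ refer to the round sphere. Put $f=m(\xi,e_0)$, $Y_A=m(\xi,e_A)$ and $\nu=m(\xi,(0,\omega))$. These determine $\xi$ on the cone, and $ds(\xi)=\pm f$. From $\nabla_A\nabla_Be_0=-\gamma_{AB}(0,\omega)$ we find
\begin{equation}\label{eq:cone}
\begin{aligned}
r\,\Lie_\xi m(e_0,e_0)&=2r\pa_rf,\\
r\,\Lie_\xi m(e_0,e_A)&=(r\pa_r-1)Y_A+\nabla_Af,\\
r\,\Lie_\xi m(e_A,e_B)&=\nabla_AY_B+\nabla_BY_A+2\nu\gamma_{AB}.
\end{aligned}
\end{equation}

If $h$ is a symmetric tensor for which the limits $\alpha_A=\lim r\,h(e_0,e_A)$ and $\beta_{AB}=\lim r\,h(e_A,e_B)$ exist on $\Gamma_\pm$, its \emph{shear} $\Sigma_\pm[h]$ is the trace-free part of $\beta_{AB}+\nabla_A\alpha_B+\nabla_B\alpha_A$. The shear of a normally very short range metric is that of $g-m$.

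Let $\xi$ be homogeneous of degree zero near infinity. Then $\Lie_\xi m(z,z)=0$ there, so $\id+\xi$ preserves this class of metrics. By \eqref{eq:cone} it changes the shear by $2\hat\nabla^2f$, where $\hat\nabla^2$ is the trace-free Hessian. This operator has injective principal symbol, so we can choose a smooth $f$ on each cone that makes the new shear orthogonal to its range. This is the normalization in Theorem~\ref{thm:nvsr}. Since $n-2\geq2$, the kernel of $\hat\nabla^2$ consists of the functions $m(\mathbf a,e_0)$ with $\mathbf a\in\RR^n$.

\section{The scattering operator at low frequency}\label{sec:low}

In this section we prove that equality of the scattering operators forces the leading part of $g_1-g_2$ at infinity to be pure gauge.

\begin{proposition}\label{prop:step}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $g_1,g_2$ be non-trapping and asymptotically Minkowski of order $\delta$, with $\cS_{g_1}=\cS_{g_2}$ and $g_1-g_2\in S^{-N}$. If $\delta\leq N<N'\leq N+c_0\delta$ and $N,N'\neq1$, then
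\[
g_1-g_2-\Lie_\xi m\in S^{-N'}\quad\text{for some }\xi\in S^{1-N}.
\]
\end{proposition}

\subsection{The Born approximation}

Write $P_j=\Box+L_{k_j}$. Let $\chi$ be smooth, zero near the origin, and equal to $1$ for $|z|\geq1/8$. For large $R$ put
\[
k_{j,R}(z)=\chi(z)k_j(Rz),\qquad k_R=R^N(k_{1,R}-k_{2,R}).
\]
Then $k_{j,R}=O(R^{-\delta})$ in $\cK^\delta$. The family $k_R$ is bounded in $S^{-N}$. It is also bounded in $\cK^\delta$: for $N\geq1+\delta$ this is immediate, and for $N<1+\delta$ the bound on $\Gamma$ follows from \eqref{eq:AM}.

\begin{lemma}\label{lem:born}
Let $g_1,g_2$ be of order $\delta$ with $g_1-g_2\in S^{-N}$, $N\geq\delta$. Let $u_0$ be a regular free wave vanishing for $t+r<1$. Let $u_j$ solve $(\Box+L_{k_{j,R}})u_j=0$ and be asymptotic to $u_0$ as $t\to-\infty$. Then for large $R$, the function $u_j(\cdot/R)$ solves the wave equation of $g_j$, and
\begin{equation}\label{eq:born1}
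\sup_tE_1(u_j-u_0,t)\leq CR^{-\delta}E_3(u_0),\qquad \sup_tE_1(u_1-u_2,t)\leq CR^{-N}E_3(u_0).
\end{equation}
If moreover $\cS_{g_1}=\cS_{g_2}$, then for every free wave $v_0$,
\begin{equation}\label{eq:born2}
\Big|\int L_{k_R}u_0\;\pa_tv_0\,dz\Big|\leq CR^{-\delta}E_3(u_0)E_0(v_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $s=t+r$. The covector $ds+C|k_{j,R}(ds,ds)|\,dt$ is future causal for $m^{-1}+k_{j,R}$. So along causal curves in $t\leq1$,
\[
\frac{ds}{dt}\geq-CR^{-\delta}\ang s\ang t^{-1-\delta}.
\]
For large $R$, the causal past of $\{|z|\leq1/4\}$ therefore lies in $\{s<1\}$. The function $u_j-u_0$ is the forward solution with source $-L_{k_{j,R}}u_0$, so $u_j=0$ for $|z|\leq1/4$. Thus the cutoff $\chi$ may be dropped from the equation, which is the first claim.

Lemma~\ref{lem:energy} gives $E_2(u_j-u_0,t)\leq CR^{-\delta}E_3(u_0)$. The difference $w=u_1-u_2$ solves $(\Box+L_{k_{1,R}})w=-R^{-N}L_{k_R}u_2$, and the same lemma gives the rest of \eqref{eq:born1}. Now
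\[
\Box w=-R^{-N}L_{k_R}u_0-R^{-N}L_{k_R}(u_2-u_0)-L_{k_{1,R}}w .
\]
By \eqref{eq:Lk} and \eqref{eq:born1}, the last two terms have norm at most $CR^{-N-\delta}E_3(u_0)$ in $L^1_tL^2_x$. If $\cS_{g_1}=\cS_{g_2}$, the energy of $w$ tends to zero at both ends. The polarized energy identity then gives $\int\Box w\,\pa_tv_0\,dz=0$, and \eqref{eq:born2} follows.
\end{proof}

\subsection{The linearized Einstein tensor}

Raising indices with $m$, set
\[
\cG[k]^{\mu\nu}=\Box k^{\mu\nu}-\pa^\mu\pa_\alpha k^{\alpha\nu}-\pa^\nu\pa_\alpha k^{\alpha\mu}+m^{\mu\nu}\pa_\alpha\pa_\beta k^{\alpha\beta}.
\]
Up to a constant, this is the linearized Einstein tensor. For $\theta\in\sphere^{n-2}$ let $\ell_\theta=t-x\cdot\theta$, which we also regard as a covector.

\begin{lemma}\label{lem:radon}
There is $c=c(n)>0$ such that the following holds, uniformly for $k$ in a bounded subset of $\cK^\delta$ and $0<\varepsilon<1$. Suppose that
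\[
\Big|\int L_ku_0\,\pa_tv_0\,dz\Big|\leq\varepsilon E_3(u_0)E_0(v_0)
\]
for all regular free waves $u_0,v_0$ such that $u_0=0$ in $t+r<1$. Then $|\cG[k]|\leq C\varepsilon^c$ on $\{t\geq0,\ |z|=100\}$.
\end{lemma}

\begin{proof}
For $F\in C_c^\infty(\RR\times\sphere^{n-2})$ put
\[
W[F](z)=\int(\pa_s^nF)(\ell_\theta(z),\theta)\,d\theta .
\]
This solves $\Box W=0$, and it vanishes in $t+r<1$ if $F$ is supported in $s\geq1$. Its Fourier transform in $x$ is a linear combination of $e^{\pm it|\eta|}|\eta|^2\hat F(\pm|\eta|,\mp\eta/|\eta|)$. So $W[F]$ is a regular free wave. If $F$ is supported in $\ang s\leq K$, then $E_3(W[F])$ is bounded by a fixed power of $K$ times a fixed $C^l$ norm of $F$.

For $\theta\neq\theta'$ consider the integral over a spacelike plane of dimension $n-2$,
\[
\cA(s,\theta,s',\theta')=\int k(\ell_\theta,\ell_{\theta'})\,\delta_0(\ell_\theta(z)-s)\,\delta_0(\ell_{\theta'}(z)-s')\,dz,
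\]
where $\delta_0$ is the Dirac mass. This may diverge. However, for $|\alpha|\geq n-1$, differentiation under the integral defines $\pa^\alpha_{s,s'}\cA$ as a symbol of order $n-2-|\alpha|$ in $(s,s')$. The symbol estimates hold with all angular derivatives, uniformly for $|\theta-\theta'|\geq1/2$. If $F,F'$ have disjoint angular supports, then
\begin{equation}\label{eq:kernel}
\int L_kW[F]\;\pa_tW[F']\,dz=\pm\int\pa_s^{n+1}\pa_{s'}^{n+2}\cA\cdot F(s,\theta)F'(s',\theta').
\end{equation}
For compactly supported $k$ this is integration by parts. In general, multiply $k$ by a cutoff at scale $\Lambda\to\infty$. The truncations are bounded in $\cK^\delta$, so by \eqref{eq:ptwise} dominated convergence applies on both sides.

Fix $|\alpha|=2n+2$ and let $\cB=\pa^\alpha_{s,s'}\pa_s^{n+1}\pa_{s'}^{n+2}\cA$. Consider a point with $s\geq2$ and $|\theta-\theta'|\geq1$, and write $K=\ang{(s,s')}$. In \eqref{eq:kernel} take $F,F'$ to be the appropriate derivatives of approximate identities of small width $\mu$. This gives
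\[
|\cB|\leq C\mu+C\varepsilon(K/\mu)^{C_1},\qquad C_1=C_1(n).
\]
Optimize in $\mu$, and take a weighted geometric mean with the symbol bound $|\cB|\leq CK^{-3n-7}$. We obtain $|\cB|\leq C\varepsilon^{c_1}K^{-3n-6}$ with $c_1=c_1(n)>0$. Now integrate $n+1$ times in $s$ from $+\infty$, and $n+2$ times in $s'$ from $\operatorname{sgn}(s')\infty$. Since $\cA$ is symmetric in its two pairs of variables, we conclude that
\begin{equation}\label{eq:Asmall}
|\pa^\alpha_{s,s'}\cA|\leq C\varepsilon^{c_1}K^{-2}\quad\text{if }|\alpha|=2n+2,\ \max(s,s')\geq2,\ |\theta-\theta'|\geq1 .
\end{equation}

Let $\zeta=dt+p\cdot dx$ with $|p|\leq1/2$, and let $\Pi=\{\zeta\cdot z=\sigma\}$ with $2\leq\sigma\leq200$. Let $\phi$ be the restriction of $\cG[k](\zeta,\zeta)$ to the Euclidean space $\Pi$. Given a unit direction in $\Pi$, choose Lorentz coordinates $(y^0,\dots,y^{n-1})$ such that $dy^0$ is a positive multiple of $\zeta$ and $\pa_1$ is the given direction. For compactly supported $k$, integrating the definition of $\cG$ in $y''=(y^2,\dots,y^{n-1})$ gives
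\begin{equation}\label{eq:gauss}
\int\cG[k]^{00}\,dy''=-\pa_1^2\int(k^{00}-k^{11})\,dy''=-\pa_1^2\int k(dy^0-dy^1,dy^0+dy^1)\,dy''.
\end{equation}
The null covectors $dy^0\mp dy^1$ are positive multiples of some $\ell_\theta,\ell_{\theta'}$, with factors bounded above and below. Moreover $\zeta$ is a convex combination of $\ell_\theta$ and $\ell_{\theta'}$. Hence $|\theta-\theta'|\geq1$, and $\max(\ell_\theta,\ell_{\theta'})\geq2$ on $\Pi$.

Apply $\pa_1^{2n}$ to \eqref{eq:gauss} and remove the support condition on $k$ as before. By \eqref{eq:Asmall}, the Radon transform of the integrable function $\Delta^n\phi$ is $O(\varepsilon^{c_1}\ang{y^1}^{-2})$. The Fourier slice theorem yields
\[
|\eta|^{2n}|\hat\phi(\eta)|\leq C\varepsilon^{c_1}\qquad(\eta\neq0).
\]
Also $\phi$ is bounded in $S^{-2}(\Pi)$, hence in $L^n$ and in $C^1$. Split $\phi$ smoothly into frequencies below $\mu$, above $1/\mu$, and in between. By Bernstein's inequality,
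\[
\sup|\phi|\leq C\big(\mu^{1/2}+\mu+\varepsilon^{c_1}\mu^{-3n}\big).
\]
Thus $\sup|\phi|\leq C\varepsilon^c$.

Finally, if $t\geq0$ and $|z|=100$, the set of $p$ with $|p|\leq1/2$ and $t+p\cdot x\geq2$ contains a ball of radius $1/8$. The values of $\cG[k](\zeta,\zeta)$ at $z$ for these $p$ control all components of $\cG[k]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $k=k_1-k_2$. Apply Lemmas~\ref{lem:born} and \ref{lem:radon} to $k_R$, and then repeat with time reversed. We obtain $|\cG[k]|\leq C\ang z^{-N-2-c\delta}$. With $c_0=\min(c,1)/2$, it follows that $\cG[k]\in S^{-N'-2}$.

Let $\mathsf Tk=-k+\frac{\tr k}{n-2}\,m$, with indices lowered by $m$, and put $h=\mathsf Tk$. Then $g_1-g_2-h\in S^{-N-\delta}$. A direct computation gives
\[
\mathsf T\cG[k]=\Box h+\Lie_Xm,\qquad X^\mu=\pa_\alpha k^{\alpha\mu}.
\]
The linearized Riemann tensor $\mathsf R$ of \eqref{eq:riem} has constant coefficients and annihilates $\Lie_Xm$. Hence $\Box\mathsf R[h]\in S^{-N'-4}$. Lemma~\ref{lem:box} shows that $\mathsf R[h]\in S^{-N'-2}$, and Lemma~\ref{lem:sv} provides $\xi$.
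\end{proof}

\section{The asymptotics of the metric}\label{sec:jets}

In this section we iterate Proposition~\ref{prop:step}. Some care is needed while $N<1$, since $\xi$ may then be unbounded and could move null infinity. From now on $g_1,g_2$ satisfy the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:nvsr}, and $\cS_{g_1}=\cS_{g_2}$.

\begin{proposition}\label{prop:jets}
There is a diffeomorphism $\Psi$ fixing null infinity such that $g_1-\Psi^*g_2\in S^{-\infty}$.
\end{proposition}

\begin{proof}
We start with $N=\delta$ and raise $N$ in steps of size between $c_0\delta/2$ and $c_0\delta$, avoiding the value $1$. At each step Proposition~\ref{prop:step} gives $\xi\in S^{1-N}$, and by \eqref{eq:pull} the diffeomorphism $\Psi=\id+\xi$ satisfies $g_1-\Psi^*g_2\in S^{-N'}$. This remains true if we change $\xi$ by an element of $S^{1-N'}$ or, when $N<1$, by a constant. We show that $\Psi$ can be chosen to fix null infinity, and then replace $g_2$ by $\Psi^*g_2$.

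The metrics of Theorem~\ref{thm:nvsr} are of every order $\delta<1$. For them we take $\delta$ so close to $1$ that the first step already has $N'>1$.

\emph{The case $N'<1$.} By \eqref{eq:frame}, the three expressions in \eqref{eq:cone} lie in $S^{1-N'}(\Gamma)$. The first shows that $f\in S^{1-N'}$. Since $Y/r\to0$, we may integrate the second from infinity to get $Y\in S^{1-N'}$. The third then gives $\nu\in S^{1-N'}$. Thus $\xi|_\Gamma\in S^{1-N'}(\Gamma)$. Subtracting an extension of it, we arrange that $\xi=0$ on $\Gamma$. Then $\Psi$ fixes $\Gamma$ pointwise, so it preserves \eqref{eq:AM} and \eqref{eq:frame}. By Lemma~\ref{lem:inv} it preserves the scattering operator.

\emph{The case $N<1<N'$.} Let $\alpha,\beta$ be the limits defining the shear of $g_1-g_2$. They vanish under \eqref{eq:frame}. Modulo $S^{1-N'}$, the three expressions in \eqref{eq:cone} equal $0$, $\alpha_A$ and $\beta_{AB}$. Integrating as before, we find that $f$ converges to a smooth function $f_\infty(\omega)$, that $Y\to\nabla f_\infty-\alpha$, that $\nu$ converges, and that
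\[
\Sigma_\pm[g_1-g_2]=2\hat\nabla^2f_\infty .
\]
Under the hypotheses of either theorem, the left side is orthogonal to the range of $\hat\nabla^2$. Hence $f_\infty=m(\mathbf a_\pm,e_0)$ on $\Gamma_\pm$ for some $\mathbf a_\pm\in\RR^n$. Subtracting a constant from $\xi$, we may assume that $\mathbf a_-=0$. It remains to show that $\mathbf a_+=0$.

The metric $g_3=\Psi^*g_2$ differs from $g_1$ by an element of $S^{-N'}$. So it is asymptotically Minkowski of order $\delta'=\min(\delta,N'-1)$. By Lemma~\ref{lem:inv}, the outgoing free waves of matched solutions for $g_1$ and $g_3$ differ by the translation $\mathbf a_+$. Apply \eqref{eq:born1} to the pair $g_1,g_3$, with a fixed $u_0\neq0$. If $v_R$ is the outgoing free wave of the rescaled solution $u_1$, we obtain
\[
E_1(v_R-u_0)=O(R^{-\delta'}),\qquad E_0\big(v_R(\cdot+\mathbf a_+/R)-v_R\big)=O(R^{-N'}).
\]
Multiplying the second relation by $R$ and letting $R\to\infty$ gives $\mathbf a_+\cdot\pa u_0=0$. A nonzero free wave of finite energy cannot have its spacetime Fourier transform supported in a hyperplane. So $\mathbf a_+=0$, and $\Psi$ fixes null infinity.

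\emph{The case $N>1$.} We now replace $\delta$ by $\delta'$ once and for all. Here $\xi\to0$, so $\Psi$ fixes null infinity, and the new metric is again of order $\delta'$. We may therefore continue indefinitely, with $N\to\infty$. The successive compositions of the diffeomorphisms in this stage differ from one another by symbols whose orders tend to $-\infty$. An asymptotic sum has the form $\id+S^{-\delta'}$, and it pulls $g_2$ back to $g_1$ modulo $S^{-\infty}$.
\end{proof}

\section{An estimate along wave fronts}\label{sec:front}

In this section we prove the local estimate that is used in both of the remaining steps. We consider operators $Q=a^{\mu\nu}\pa_\mu\pa_\nu+q^\mu\pa_\mu$ with $a$ Lorentzian.

\subsection{Progressing waves}\label{sec:prog}

Let $\tau$ solve $a(d\tau,d\tau)=0$, with $d\tau\neq0$ and $\tau$ increasing toward the future. Put $\mathcal T=2a^{\mu\nu}\pa_\nu\tau\,\pa_\mu+Q\tau$, and solve the transport equations $\mathcal Tc_1=0$ and $\mathcal Tc_{l+1}=-Qc_l$. Then
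\begin{equation}\label{eq:prog}
u^s=\sum_{l=1}^Mc_l\frac{(\tau-s)_+^l}{l!}+v^s,\qquad\text{where }\ Qv^s=-(Qc_M)\frac{(\tau-s)_+^M}{M!},
\end{equation}
solves $Qu^s=0$. We take $v^s$ to have zero Cauchy data at the initial time. By energy estimates it is $C^{M-n}$ in $(z,s)$.

Suppose that $M\geq n+4$ and that, in the region of interest, $v^s=0$ for $\tau\leq s$. Let $U^s$ be given by the formula for $u^s$ with $\tau-s$ in place of $(\tau-s)_+$, and with the same $v^s$. Then $U^s=u^s$ for $\tau\geq s$, and locally
\begin{equation}\label{eq:U}
U^s=B^s\cdot(\tau-s),\qquad |QU^s|\leq A\,(s-\tau)_+ ,
\end{equation}
for some constant $A$. Here $B^s$ is $C^2$ and equals $c_1$ on $\{\tau=s\}$.

\subsection{The estimate}

Let
\[
D=\{|x-x_0|\leq2(t-t_0),\ t\leq t_1\},\qquad0<t_1-t_0\leq2 .
\]
Let $Q_1,Q_2$ be operators on $D$ with $a_j^{00}=1$ and with $a_j$ close to $m^{-1}$, so that the lateral boundary of $D$ is spacelike. Put $b=a_1-a_2$. We assume that
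\begin{equation}\label{eq:hyp}
\|a_j\|_{C^1}+\|q_j\|_{C^0}\leq A,\qquad|q_1-q_2|\leq A|b| .
\end{equation}
Let $\tau_j$ solve the eikonal equation of $Q_j$, with $\pa_t\tau_j\geq1/A$, $\|d\tau_j\|_{C^1}\leq A$ and $|\tau_1-\tau_2|\leq A$. Fix $s_0\geq\min_D\tau_1$. For $s_0\leq s\leq\max_D\tau_1$, let $U_j^s$ satisfy \eqref{eq:U} for $Q_j$ and $\tau_j$, with $B_j^s\geq1/A$ and $\|B_j^s\|_{C^2}\leq A$. Write $D_s=D\cap\{\tau_1\geq s\}$ and $w^s=U_1^s-U_2^s$, and let
\[
\Lambda=\sup_{s}\ \sup_{D_s\cap\{t=t_1\}}\big(|w^s|+|\pa w^s|\big).
\]

\begin{lemma}\label{lem:front}
There is $C$, depending only on $A$ and $n$, such that for $\lambda\geq C$,
\[
\int_{D_{s_0}}e^{\lambda(t-t_1)}|b(d\tau_2,d\tau_2)|^2\,dz\leq\frac C\lambda\int_De^{\lambda(t-t_1)}|b|^2\,dz+C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Put $\phi=\tau_1-\tau_2$ and $w=w^s$. On $D_s$ we have $Q_1U_1^s=0$ and $(s-\tau_2)_+\leq|\phi|$. So \eqref{eq:U} and \eqref{eq:hyp} give
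\begin{equation}\label{eq:Qw}
|Q_1w|\leq|(Q_1-Q_2)U_2^s|+|Q_2U_2^s|\leq C(|b|+|\phi|)\quad\text{on }D_s .
\end{equation}
For a function $\psi$, write $d'\psi=d\psi-(\pa_t\psi/\pa_t\tau_1)\,d\tau_1$. On a level set of $\tau_1$, this depends only on the restriction of $\psi$ to that level set. Consider the energy current
\[
J^\mu=2a_1^{\mu\nu}\pa_\nu w\,\pa_tw-\delta^\mu_0\big(a_1(dw,dw)-w^2\big).
\]
It satisfies $\pa_\mu J^\mu=2Q_1w\,\pa_tw+O(|\pa w|^2+w^2)$, and $J^0$ is comparable to $|\pa w|^2+w^2$. It is nonnegative on future causal covectors, and
\[
J(d\tau_1)=\pa_t\tau_1\big(w^2-a_1(d'w,d'w)\big)\geq c\,(w^2+|d'w|^2).
\]
Integrate the divergence of $e^{\lambda(t-t_1)}J$ over $D_s$. The lateral boundary term has the same sign as the flux through $N_s=D\cap\{\tau_1=s\}$, and we discard it. For large $\lambda$, the term $\lambda J^0$ absorbs the quadratic errors. By Cauchy--Schwarz and \eqref{eq:Qw},
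\begin{equation}\label{eq:flux}
\int_{N_s}e^{\lambda(t-t_1)}(w^2+|d'w|^2)\leq\frac C\lambda\int_{D_s}e^{\lambda(t-t_1)}(|b|^2+\phi^2)+C\Lambda^2 .
\end{equation}

On $N_s$ we have $w=-U_2^s=B_2^s\phi$. Hence $|\phi|+|d'\phi|\leq C(|w|+|d'w|)$ there. Next, $d\tau_2+d'\phi$ is a bounded multiple of the $a_1$-null covector $d\tau_1$. Therefore
\[
|b(d\tau_2,d\tau_2)|=|a_1(d\tau_2,d\tau_2)|\leq C|d'\phi| .
\]
So the left side of \eqref{eq:flux} controls the weighted integral of $|b(d\tau_2,d\tau_2)|^2+\phi^2$ over $N_s$. Integrate in $s$ over its bounded range and use the coarea formula. For large $\lambda$, the $\phi^2$ term on the right is absorbed by the one on the left.
\end{proof}

We shall combine Lemma~\ref{lem:front} with two elementary observations.

First, a quadratic form that vanishes on an open subset of the null cone of $m^{-1}$ is a multiple of $m^{-1}$. Any such subset therefore contains finitely many covectors $\zeta_i$ with
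\begin{equation}\label{eq:alg}
|b|^2\leq C\sum_i|b(\zeta_i,\zeta_i)|^2\quad\text{for all symmetric $b$ with }b^{00}=0 .
\end{equation}
This inequality is stable under small changes of the $\zeta_i$.

Second, in any coordinates in which $dt$ is timelike, we attach to a metric $g$ the operator
\begin{equation}\label{eq:Q}
Q=\varkappa^{-1}P=a^{\mu\nu}\pa_\mu\pa_\nu+\varkappa^{-1}\pa_\mu(\varkappa a^{\mu\nu})\pa_\nu,\qquad\varkappa=|\det g|^{1/2}g^{00}.
\end{equation}
It has $a^{00}=1$. If two metrics have the same $Q$ on a connected set, then $\varkappa_1/\varkappa_2$ is constant there. If that constant is $1$, the metrics are equal.

\section{The metric near timelike infinity}\label{sec:infty}

By Proposition~\ref{prop:jets} we may assume that $g_1-g_2\in S^{-\infty}$. In this section we show that the difference can be made to vanish identically for large $|t|$.

\begin{proposition}\label{prop:infty}
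There are $T$ and a diffeomorphism $\Psi$ with $\Psi-\id\in S^{-\infty}$ such that $g_1=\Psi^*g_2$ for $|t|\geq T$.
\end{proposition}

Outside a compact set, let $Q_j$ be the operators \eqref{eq:Q} and let $b=a_1-a_2$. We may take $\delta$ irrational.

\subsection{Wave coordinates}

\begin{lemma}\label{lem:gauge}
After pulling back $g_2$ by a diffeomorphism in $\id+S^{-\infty}$, we have $|q_1-q_2|\leq C|t|^{-1-\delta}|b|$ for large $|t|$.
\end{lemma}

\begin{proof}
We work in $t\geq0$; the other half is the same. The coordinate functions satisfy $P_1z\in S^{-1-\delta}$. By Lemma~\ref{lem:box}, an error in $S^{-1-l\delta}$ is reduced to $S^{-1-(l+1)\delta}$ by a correction in $S^{1-l\delta}$. Summing asymptotically, we find $y$ with $y-z\in S^{1-\delta}$ such that $P_1y$, and hence also $P_2y$, is rapidly decreasing with all derivatives.

For large $t$, solve $P_j\zeta_j=-P_jy$ backward from $t=+\infty$, using \eqref{eq:energy} with translations. Near a point $z_0$, the solution depends only on the source in $\{|z|\geq c|z_0|\}$. So $\zeta_j$ is also rapidly decreasing with all derivatives.

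Put $y_j=y+\zeta_j$. Since $\pa y_j$ tends to the identity matrix, the equation $y_2\circ\Psi=y_1$ defines for large $t$ a map with $\Psi-\id\in S^{-\infty}$. We extend it to a diffeomorphism by cutting off $\Psi-\id$ at a large time. After pulling back, both operators annihilate $y_1$ for large $t$. Thus
\[
(q_1-q_2)^\mu\pa_\mu y_1=-b^{\mu\nu}\pa_\mu\pa_\nu y_1 ,
\]
and $\pa^2y_1\in S^{-1-\delta}$.
\end{proof}

Define
\[
H(R)=\sup_{|t|\geq R}t^2|b(t,x)| ,
\]
which is a rapidly decreasing function of $R$. Let $u_1,u_2$ be matched solutions. Then $Q_1(u_1-u_2)=-(Q_1-Q_2)u_2$, and by \eqref{eq:matched} the energy of $u_1-u_2$ tends to zero at both ends. So \eqref{eq:energy} and Lemma~\ref{lem:gauge} give, for large $R'$,
\begin{equation}\label{eq:far}
\sup_{|t|\geq R'}E_0(u_1-u_2,t)\leq CH(R')\sum_{\pm}\sum_{|\alpha|\leq1}E_0(\pa^\alpha u_2,\pm R').
\end{equation}

\subsection{Comparison of two scales}

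\begin{lemma}\label{lem:scales}
There is $\kappa>0$ with the following property. For every $\eta\in(0,1/2)$ there is $C_\eta$ such that for all large $R$,
\[
H(R)\leq R^{C_\eta}H(R^{1+\kappa})^{1-2\eta}.
\]
\end{lemma}

\begin{proof}
Put $R'=R^{1+\kappa}$ and $\varrho=R/R'=R^{-\kappa}$. We rescale by $R'$, so that the original times $R$ and $R'$ become $\varrho$ and $1$. Denote the rescaled operators, again normalized by $a^{00}=1$, by $\hat Q_j$. By symmetry it is enough to estimate $b$ at a rescaled point $(t_0,x_0)$ with $\varrho\leq t_0\leq1$. All constants below are independent of this point and of $R$, and the exponent in $R^C$ may change from line to line.

\emph{Step 1: plane waves.} Let $\chi_1(t)$ vanish for $t\leq-2$ and equal $1$ for $t\geq-1$. Let $\chi_2(z)$ vanish near $0$ and equal $1$ for $|z|\geq1/6$. Set
\[
\tilde Q_j=\Box+\chi_1(t)\chi_2(z/\varrho)(\hat Q_j-\Box).
\]
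The coefficients of $\tilde Q_j-\Box$ are $O(R^{-\delta+(l+1)\kappa})$ in $C^l$. Fix $l_0$ large, depending only on $n$, and take $\kappa=\delta/(4l_0+4)$. Then these coefficients are $O(R^{-\delta/2})$ in $C^{l_0}$, and $R^{-\delta/2}=o(\varrho)$.

Fix $\theta\in\sphere^{n-2}$. By the method of characteristics, the eikonal equation of $\tilde Q_j$ has a smooth solution $\tau_j$ on $\{t\leq3\}$ that equals $\ell_\theta$ for $t\leq-2$. It satisfies $\tau_j-\ell_\theta=O(R^{-\delta/2})$ in $C^{l_0-2}$. Let $u_j^s$ be the solution of $\tilde Q_ju=0$ that equals $(\ell_\theta-s)_+$ for $t\leq-2$. It has the form \eqref{eq:prog} for every $M$, with $c_1=1$ and $c_2=\dots=c_M=0$ for $t\leq-2$. It is supported in $\{\tau_j\geq s\}$.

We only use the range $|x-x_0|\leq20$, $|s+x_0\cdot\theta|\leq20$. Define $U_j^s$ using $M=n+4$. If $l_0$ was chosen large enough, then on this range \eqref{eq:U} holds with a uniform constant, and $B_j^s=1+O(R^{-\delta/2})$ in $C^2$.

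We also need higher derivatives. On this range, every derivative of $u_j^s$ in $(z,s)$ is bounded on $\{\tau_j>s\}$ by a power of $R$. To see this, take $M$ large in \eqref{eq:prog} and differentiate the characteristic, transport and wave equations. At each order, the highest derivatives satisfy a linear system whose coefficients are uniformly bounded. Its source is polynomial in the derivatives already estimated and in the derivatives of the coefficients of $\tilde Q_j$.

From now on we take $s\geq\varrho/2$. On $\{\tau_j\geq s\}$ we then have $\ell_\theta\geq\varrho/3$, hence $|z|>\varrho/6$. So the cutoff $\chi_2$ has no effect on solutions supported in this set.

\emph{Step 2: the waves nearly agree at late times.} Let $V_j^s=\int_s^\infty u_j^{s'}\,ds'$. This is the solution that equals $\frac12(\ell_\theta-s)_+^2$ for $t\leq-2$. Multiply its Cauchy data at $t=-2$ by a fixed compactly supported cutoff in $x-x_0$, equal to $1$ for $|x-x_0|\leq30$, and call the resulting solution $\check V_j$. It agrees with $V_j^s$ for $|x-x_0|\leq20$ and $-2\leq t\leq3$. It is supported in $\{\tau_j\geq s\}$ at these times, and its first and second derivatives are bounded in $L^2$.

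Write $\varepsilon$ for any quantity of the form $R^CH(R')$. For $-2\leq t\leq-1$, the coefficients of $\tilde Q_1-\tilde Q_2$ are $O(\varepsilon)$ by Lemma~\ref{lem:gauge}. Hence $E_0(\check V_1-\check V_2,-1)\leq\varepsilon$.

For $-1\leq t\leq3$, the function $\check V_j$ solves the rescaled wave equation of $g_j$. Extend $\check V_2$ from this slab to a global solution $u_2$ of that equation, and let $u_1$ be the solution for $g_1$ matched to it. By \eqref{eq:far}, $E_0(u_1-u_2,t)\leq\varepsilon$ for $|t|\geq1$. In particular $u_1-\check V_1$ has energy at most $\varepsilon$ at $t=-1$. As it solves the equation of $g_1$, the same is true for $1\leq t\leq3$. Therefore $E_0(\check V_1-\check V_2,t)\leq\varepsilon$ for $1\leq t\leq3$. By Hardy's inequality,
\begin{equation}\label{eq:V}
\|(V_1^s-V_2^s)(t,\cdot)\|_{L^2(|x-x_0|\leq20)}\leq\varepsilon,\qquad1\leq t\leq3 .
\end{equation}

\emph{Step 3: interpolation up to the front.} We use the Gagliardo--Nirenberg inequality on a bounded Lipschitz domain $\mathcal C$: given $\eta$, there is $l$ such that
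\begin{equation}\label{eq:GN}
\|\psi\|_{C^2(\mathcal C)}\leq C\|\psi\|_{L^2(\mathcal C)}^{1-\eta}\|\psi\|_{C^l(\mathcal C)}^\eta .
\end{equation}
Suppose that $\min(\tau_1,\tau_2)(z)\geq s$, with $2\leq t\leq5/2$, $|x-x_0|\leq4$ and $|s+x_0\cdot\theta|\leq10$. Since $d\tau_j$ is close to $\ell_\theta$, the cone
\[
(z,s)+\{(t',x',s'):\ 0<t'<1/2,\ |x'|<t'/4,\ 0<s'<t'/4\}
\]
lies behind both fronts. Apply \eqref{eq:GN} to $V_1-V_2$ on this cone, using \eqref{eq:V} and Step~1. There $w^s=U_1^s-U_2^s$ equals $-\pa_s(V_1^s-V_2^s)$. We obtain
\begin{equation}\label{eq:top}
|w^s(z)|+|\pa w^s(z)|\leq\varepsilon_1:=R^{C}H(R')^{1-\eta},
\end{equation}
where $C$ now depends on $\eta$.

Suppose instead that $t=2$ and $\tau_1(z)\geq s>\tau_2(z)$. Increase $t$ until reaching the point $z^*$ at which $\tau_2=s$. The distance moved is $o(1)$, so \eqref{eq:top} holds at $z^*$. There $U_2^s=0$, while $U_1^s\geq c|z^*-z|$. Hence $|z^*-z|\leq C\varepsilon_1$. Since $w^s$ is uniformly bounded in $C^2$, \eqref{eq:top} holds at $z$ as well, up to a constant factor.

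\emph{Step 4: conclusion.} Apply Lemma~\ref{lem:front} on the cone $D$ with vertex $(t_0,x_0)$ and $t_1=2$, taking $s_0=\max(\varrho/2,\min_D\tau_1)$. On $D$ we have $\tilde Q_j=\hat Q_j$. The hypothesis \eqref{eq:hyp} holds uniformly by Lemma~\ref{lem:gauge}, because $R'R^{-1-\delta}\leq1$. Step~3 gives $\Lambda\leq C\varepsilon_1$.

By compactness there is a finite set $\Theta\subset\sphere^{n-2}$ such that, for every closed hemisphere, the covectors $\ell_\theta$ with $\theta\in\Theta$ in that hemisphere satisfy \eqref{eq:alg}. If $z\in D$ and $x\cdot\theta\leq0$, then $\ell_\theta(z)\geq\varrho$, so $z$ lies in the set $D_{s_0}$ belonging to $\theta$. Summing the estimates over $\theta\in\Theta$ therefore gives
\[
\int_De^{\lambda(t-2)}|b|^2\leq\frac C\lambda\int_De^{\lambda(t-2)}|b|^2+C\varepsilon_1^2 .
\]
Fixing $\lambda$ large, we get $\|b\|_{L^2(D)}\leq C\varepsilon_1$. Since $b$ is rapidly decreasing, all derivatives of its rescaling are bounded on $D$. So \eqref{eq:GN} yields $|b(t_0,x_0)|\leq C\varepsilon_1^{1-\eta}$.

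This bounds $t^2|b|$ for $R\leq|t|\leq R'$ in the original variables. For $|t|\geq R'$ we use $H(R')\leq H(R')^{1-2\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:infty}]
Choose $\eta$ so that $(1+\kappa)(1-2\eta)=1+\epsilon$ with $\epsilon>0$. We may assume that $C_\eta>0$. Define $N(R)\in(-\infty,\infty]$ by $H(R)=R^{-N(R)}$. Lemma~\ref{lem:scales} says that for large $R$,
\[
N(R)\geq(1+\epsilon)N(R^{1+\kappa})-C_\eta .
\]
Since $H$ is rapidly decreasing, there is $T$ such that for $R\geq T$ this inequality holds and $N(R)\geq2C_\eta/\epsilon$. Then $N(R)\geq N(R^{1+\kappa})+C_\eta$ for all $R\geq T$. Iteration gives $N(T)=\infty$, that is, $b=0$ for $|t|\geq T$.

By Lemma~\ref{lem:gauge}, $Q_1=Q_2$ there. Both $\varkappa_j$ tend to $1$ at infinity, so $g_1=g_2$ for $|t|\geq T$.
\end{proof}

\section{Continuation into the interior}\label{sec:interior}

We may now assume that $g_1=g_2$ for $|t|\geq T$, with $T$ large. By \eqref{eq:matched} and \eqref{eq:energy}, matched solutions coincide in both half-spaces. In this section we extend the identity map of $\{t>T\}$ to a global isometry.

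\subsection{Corresponding points}

\begin{definition}
We write $p_1\sim p_2$ if $u_1(p_1)=u_2(p_2)$ for all matched spatially compact solutions.
\end{definition}

This relation is closed, and $p\sim p$ if $|t(p)|\geq T$. For $t_*<\min(-T,t(p))$, let $K_j(p)$ be the intersection of $\{t=t_*\}$ with the causal past of $p$ for $g_j$. It is a nonempty compact set.

\begin{lemma}\label{lem:sep}
Each point is related to at most one point, in either direction. If $p_1\sim p_2$, then $K_1(p_1)$ and $K_2(p_2)$ have the same convex hull.
\end{lemma}

\begin{proof}
For either metric, let $G_p$ be the difference of the forward and backward fundamental solutions with pole $p$. It is supported in $J^+(p)\cup J^-(p)$, and its wave front set is the union of all null bicharacteristics passing over $p$ \cite[Theorem~6.5.3]{DH}. By Green's formula, the functional $u\mapsto u(p)$ determines the Cauchy data of $G_p$ on $\{t=t_*\}$.

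A boundary point of $K(p)$ lies in $J^-(p)\setminus I^-(p)$, hence on a null geodesic from $p$. So the support of these Cauchy data lies in $K(p)$ and contains its boundary. This proves the second statement.

For the first we show that solutions separate points. If $G_p=G_{p'}$ with $p\neq p'$, then every null geodesic through $p$ passes through $p'$, and conversely. By causality and symmetry, we may assume that all of them meet $p'$ to the past of $p$. Beyond $p'$ each of them lies in $I^-(p)$, since its points can also be reached by a broken null geodesic. Then $K(p)$ has empty boundary for $t_*$ very negative, which is absurd.
\end{proof}

Consider the open future sets of $g_1$ that carry a smooth map $\Phi$ with $p\sim\Phi(p)$ and $\Phi^*g_2=g_1$. Let $F$ be their union. By Lemma~\ref{lem:sep} the maps fit together to an injective map $\Phi$ on $F$. The set $F$ contains $\{t>T\}$, where $\Phi=\id$. It is connected, so $\Phi$ preserves the time orientation.

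\begin{proposition}\label{prop:all}
$F=\RR^n$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:all}}

Suppose that the closed set $X=\RR^n\setminus F$ is nonempty.

\emph{Step 1: a spacelike boundary point.} We argue as in the construction of maximal Cauchy developments \cite{CG,Sb}. For $o\in X$ the set $J^+(o)\cap X$ is compact, since $X\subset\{t\leq T\}$. Maximizing a time function on it, we find $o'\in X$ with $J^+(o')\cap X=\{o'\}$. If $o''\in I^-(o')$ is close to $o'$, then $J^+(o'')\cap X$ lies in a small neighborhood of $o'$. The Lorentzian distance from $o''$ attains a positive maximum on this set at some point $p_1$. Near $p_1$ this distance is smooth, with timelike gradient.

Hence there are coordinates $(\tilde t,\tilde x)$ centered at $p_1\in X$ such that $g_1=m$ at $p_1$, $\tilde t$ increases toward the future, and $\{\tilde t>0\}\subset F$.

\emph{Step 2: the corresponding point.} Fix $p^+\in I^+(p_1)\cap F$ and $t_*$ with $t_*+3<\min(-T,t(p_1))$. For $z\in F$ near $p_1$ we have $\Phi(z)\in I^-(\Phi(p^+))$. We also have $t(\Phi(z))>t_*+3$, since otherwise $\Phi(z)=z$ by Lemma~\ref{lem:sep}. So $\Phi(z)$ stays in a compact set. Every limit point as $z\to p_1$ is related to $p_1$. Thus $\Phi(z)$ converges to the unique point $p_2$ with $p_1\sim p_2$.

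By prescribing data on a smooth spacelike Cauchy surface through $p_1$ \cite{BS}, choose spatially compact solutions $y_1^0,\dots,y_1^{n-1}$ for $g_1$ with independent differentials at $p_1$. Let $y_2^\mu$ be matched to them. On $F$ we have $y_1=y_2\circ\Phi$, so the Gram matrices $g_j^{-1}(dy_j^\mu,dy_j^\nu)$ agree at corresponding points. By continuity, $y_2$ is a coordinate system at $p_2$.

The local diffeomorphism $y_2^{-1}\circ y_1$ agrees with $\Phi$ on $F$ near $p_1$. We use it to transfer $g_2$ and its solutions to a neighborhood of $p_1$. There, the two metrics agree for $\tilde t\geq0$, and so do matched solutions. The operators \eqref{eq:Q}, formed in the coordinates $(\tilde t,\tilde x)$, both annihilate $y_1$. As in Lemma~\ref{lem:gauge}, they satisfy \eqref{eq:hyp} near $p_1$.

\emph{Step 3: first arrivals.} Let $z_*$ be a point of the common convex hull of $K_1(p_1)$ and $K_2(p_2)$ at which $|x|$ is largest. It is an extreme point, so it is a boundary point of both sets. Hence $z_*$ is joined to $p_j$ by an achronal null geodesic $\gamma_j$ of $g_j$.

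The past of a point of $\gamma_j$ near $z_*$ meets $\{t=t_*\}$ in a smooth domain. This domain is contained in $\{|x|\leq|x(z_*)|\}$ and has $z_*$ on its boundary. The resulting tangency determines the direction of $\gamma_j$ at $z_*$. So $\gamma_1=\gamma_2$ for $t_*\leq t\leq t_*+3$.

Let $z_0=(t_*+1,x_0)$ be the point of this common segment at time $t_*+1$. Since $\gamma_j$ remains achronal to the past of $z_0$, it is the only causal curve from $z_0$ to $p_j$. For the same reason, no point of $\gamma_j$ after $z_0$, up to and including $p_j$, is conjugate to $z_0$ \cite[Chapter~10]{ON}.

Now apply the implicit function theorem to the exponential map. For $x'$ near $x_0$ it gives a smooth function $\tau_j(z;x')$, defined for $z$ near the segment of $\gamma_j$ from time $t_*+2$ to $p_j$, such that $z$ is joined to the point $(\tau_j,x')$ by a null geodesic close to $\gamma_j$. Its level sets are pieces of light cones, so it solves the eikonal equation. It increases toward the future, and $d\tau_j\neq0$. As $x'$ varies, the directions of $d\tau_2(p_2;x')$ cover an open set of null directions. Indeed, every null geodesic through $p_2$ close to $\gamma_2$ passes close to $z_0$.

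Clearly $\tau_j(z;x')\geq s$ implies $z\in J^+((s,x'))$. The converse holds for $z$ near $p_j$ and $(s,x')$ near $z_0$. To see this, let $s'\in[s,t_*+2]$ be maximal with $(s',x')\in J^-(z)$. As $z\to p_j$ and $(s,x')\to z_0$, we have $s'\to t_*+1$, because the causal relation is closed and $z_0\notin I^-(p_j)$. So $(s',x')$ is joined to $z$ by a null geodesic. These geodesics converge to $\gamma_j$, by its uniqueness. Hence $s'=\tau_j(z;x')$.

\emph{Step 4: conclusion.} Construct the solutions \eqref{eq:prog} for $P_j$ and $\tau_j(\cdot\,;x')$, with $M=n+4$ and initial time $t_*+2$. At that time let $c_2=\dots=c_M=0$, and let $c_1$ be a nonnegative bump function that is supported close to $\gamma_1=\gamma_2$ and positive on it. The amplitudes are then supported in a thin tube about $\gamma_j$, up to a Cauchy surface slightly later than $p_j$. The remainder $v^s$ is supported in $J^+((s,x'))$. By Step~3, it vanishes for $\tau_j\leq s$ near $p_j$. So for $(s,x')$ near $z_0$ we obtain functions $U_j^s$ near $p_j$ that satisfy \eqref{eq:U} with $B_j^s\geq c>0$.

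The solutions $u_1^s$ and $u_2^s$ have the same compactly supported Cauchy data at time $t_*+2$. Approximating these data by smooth ones, we see that $u_1^s=u_2^s$ in $\{\tilde t>0\}$. Comparing supports gives $\tau_1=\tau_2$ there. Hence $U_1^s=U_2^s$ on $\{\tilde t>0,\ \tau_1\geq s\}$.

Choose finitely many $x'$ near $x_0$ such that the covectors $d\tau_2(p_2;x')$ satisfy \eqref{eq:alg}. Apply Lemma~\ref{lem:front} to each of them on
\[
D=\{|\tilde x|\leq2(\tilde t+\epsilon),\ \tilde t\leq\epsilon\},
\]
with $\epsilon$ small and $s_0=\min_D\tau_1$. In each case $\Lambda=0$. Summing the estimates and taking $\lambda$ large gives $b=0$ on $D$. Thus $Q_1=Q_2$ on $D$. Since the metrics agree for $\tilde t\geq0$, they agree on $D$. By backward uniqueness, matched solutions agree on $D$ as well.

A future causal curve can leave the interior of $D$ only through its top, which lies in $F$. So the union of $F$ with the interior of $D$ is an open future set of the kind used to define $F$. It contains $p_1\in X$, which is a contradiction. \qed

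\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:nvsr}}

By Proposition~\ref{prop:all}, $\Phi$ is an injective local isometry defined on all of $\RR^n$. Exchanging the two metrics shows that it is onto. It is the identity for $|t|\geq T$.

For $|t|\leq T$ and $|x|$ large, $\Phi$ takes the $g_1$-geodesics normal to $\{t=T\}$ to the $g_2$-geodesics with the same initial conditions. As $g_1-g_2\in S^{-\infty}$, the geodesic equation shows that $\Phi-\id\in S^{-\infty}$. Composing $\Phi$ with the diffeomorphisms of Propositions~\ref{prop:jets} and \ref{prop:infty} gives an isometry between the original metrics that fixes null infinity. The converse was proved in Lemma~\ref{lem:inv}. \qed

\appendix

\section{Constant coefficient equations for symbols}

We collect here the two facts about symbols that were used above.

\begin{lemma}\label{lem:box}
Let $\mu,\mu'>0$.
\begin{enumerate}
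\item If $\phi\in S^{-\mu}$ and $\Box\phi\in S^{-\mu'-2}$, then $\phi\in S^{-\mu'}$.
\item If $\mu\neq1$ and $f\in S^{-\mu-1}$ on $\{t\geq0\}$, then there is $\zeta\in S^{1-\mu}$ on $\{t\geq0\}$ with $\Box\zeta=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_+$ be the forward fundamental solution of $\Box$. It is homogeneous of degree $2-n$ and supported in the forward cone. For $f\in S^{-\mu-2}$ and $t\geq0$ set
\[
Gf(z)=\langle G_+(y),f(z+y)\rangle .
\]
To define this, decompose smoothly into the pieces $|y|\leq\ang z/2$ and $|y|\sim2^j\ang z$, $j\geq0$. Near the support of $G_+$ we have $\ang{z+y}\geq c(\ang z+|y|)$. By homogeneity the pieces contribute $O(\ang z^{-\mu})$ and $O(2^{-j\mu}\ang z^{-\mu})$ respectively. Since $G$ commutes with derivatives, it maps $S^{-\mu-2}$ continuously to $S^{-\mu}$ on $\{t\geq0\}$.

The identities $\Box Gf=f$ and $G\Box\phi=\phi$ hold for compactly supported functions. They extend to $f\in S^{-\mu-2}$ and $\phi\in S^{-\mu}$, because truncations converge in symbol spaces of slightly larger order. This proves (1) in $t\geq0$, and time reversal gives the rest.

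For (2), the one-form $G(df)\in S^{-\mu}$ is closed. So it equals $d\zeta$, and the additive constant can be chosen so that $\zeta\in S^{1-\mu}$. The function $\Box\zeta-f$ has zero differential and tends to zero, so it vanishes.
\end{proof}

For a symmetric tensor $h$ let
\begin{equation}\label{eq:riem}
\mathsf R[h]_{\alpha\beta\mu\nu}=\pa_\alpha\pa_\mu h_{\beta\nu}-\pa_\alpha\pa_\nu h_{\beta\mu}-\pa_\beta\pa_\mu h_{\alpha\nu}+\pa_\beta\pa_\nu h_{\alpha\mu}.
\end{equation}
The next lemma is the classical theorem of Saint-Venant, with symbol estimates.

\begin{lemma}\label{lem:sv}
Let $0<N<N'$ with $N,N'\neq1$. If $h\in S^{-N}$ and $\mathsf R[h]\in S^{-N'-2}$, then $h-\Lie_\xi m\in S^{-N'}$ for some $\xi\in S^{1-N}$.
\end{lemma}

\begin{proof}
We first prove a Poincar\'e lemma. Let $0<\mu<\mu'$ with $\mu,\mu'\neq1$, and let $\omega\in S^{-\mu}$ be a one-form with $d\omega\in S^{-\mu'-1}$. Put
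\[
\omega'(z)=\int_{\lambda_0}^1\lambda\,(d\omega)_{\lambda z}(z,\cdot)\,d\lambda,
\]
with $\lambda_0=0$ if $\mu'<1$ and $\lambda_0=\infty$ if $\mu'>1$. Outside the unit ball, $\omega'\in S^{-\mu'}$ and $d\omega'=d\omega$. That region is simply connected, so $\omega-\omega'=d\phi$ there, and after adding a constant $\phi\in S^{1-\mu}$. Thus $\omega=d\phi$ modulo $S^{-\mu'}$.

Apply this to the forms $(\pa_\alpha h_{\beta\nu}-\pa_\beta h_{\alpha\nu})\,dz^\nu$, whose differentials are given by $\mathsf R[h]$. We obtain $\phi_{\alpha\beta}=-\phi_{\beta\alpha}\in S^{-N}$ with
\[
\pa_\nu\phi_{\alpha\beta}=\pa_\alpha h_{\beta\nu}-\pa_\beta h_{\alpha\nu}\quad\text{modulo }S^{-N'-1}.
\]
It follows that the forms $(h_{\beta\nu}+\phi_{\beta\nu})\,dz^\beta$ are closed modulo $S^{-N'-1}$. Hence $h_{\beta\nu}+\phi_{\beta\nu}=2\pa_\beta\xi_\nu$ modulo $S^{-N'}$, with $\xi\in S^{1-N}$. Taking the symmetric part finishes the proof.
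\end{proof}

\end{document}
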